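\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\sa}{\mathsf a}
\newcommand{\sff}{\mathsf f}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{\bf The Sharp Arithmetic Condition for $1/2$-H\"older Continuity of the Spectral Measures of Quasi-Periodic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liu and Yuan showed that the spectral measures of the almost Mathieu operator are $1/2$-H\"older continuous, uniformly in the phase, when $|\lambda|<e^{-C\beta(\alpha)}$ for a large constant $C$. We prove that this property holds if and only if $\sum_n a_{n+1}^2|\lambda|^{q_n}<\infty$, where $a_n$ and $q_n$ are the partial quotients and denominators of $\alpha$. The threshold is therefore $e^{-2\beta}$. For $e^{-2\beta}<|\lambda|<e^{2\beta}$ we show that even the integrated density of states has no H\"older exponent. For a general analytic potential, not necessarily small, we prove $1/2$-H\"older continuity at all energies that are subcritical in a strip $|\Im x|\le\eta$ with $\eta>\beta/\pi$. The constant $1/\pi$ is optimal.
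\end{abstract}

\section{Introduction and the main results}

This paper concerns the operators on $\ell^2(\Z)$ given by
\begin{equation}
(H_{\lambda v,\alpha,x}u)_j=u_{j+1}+u_{j-1}+\lambda v(x+j\alpha)u_j ,
\end{equation}
with $v$ real analytic on $\T=\R/\Z$, $\lambda\in\R$ and $\alpha$ irrational. The choice $v(x)=2\cos2\pi x$ gives the almost Mathieu operator (AMO). We write $\Sigma$ for the spectrum, $\mu_x^f$ for the spectral measure of a vector $f$, and $N$ for the integrated density of states (IDS). Let $a_n$ be the partial quotients of $\alpha$, let $p_n/q_n$ be its convergents, and put
\[
\beta=\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}.
\]
We ask when there is a constant $C$ such that
\begin{equation}\label{H}
\mu_x^f(J)\le C|J|^{1/2}\|f\|_{\ell^1}^2
\end{equation}
for all phases $x$, all $f\in\ell^1(\Z)$ and all intervals $J$.

For Diophantine $\alpha$ and small $\lambda$, the IDS is $1/2$-H\"older by the work of Hadj Amor \cite{Amo} and Avila--Jitomirskaya \cite{AJ1}. Avila \cite{A0} extended this to $\beta=0$. The stronger estimate \eqref{H} was proved for Diophantine $\alpha$ by Avila and Jitomirskaya \cite{AJ2}, and Li, You and Zhou \cite{LYZ} later found the local distribution of the measures in that case. For $\beta<\infty$, Liu and Yuan \cite{LY} proved \eqref{H} when $v$ is analytic near $\{|\Im x|\le C\beta\}$ and $\lambda$ is small, and for the AMO when $|\lambda|<e^{-C\beta}$. Their $C$ is a large unspecified constant. Under hypotheses of the same kind, Liu and Shi \cite{LS} showed that $\Sigma$ is homogeneous, that is, $|\Sigma\cap(E-r,E+r)|\ge cr$ for $E\in\Sigma$ and $0<r<1$.

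Explicit constants are known for the IDS. After \cite{GS,YZ,HZ}, Han and Schlag \cite{HS} proved that it is H\"older continuous where the Lyapunov exponent exceeds $4\beta$ times the acceleration. For the AMO, with Aubry duality, this covers $|\ln|\lambda||>4\beta$. In the other direction, Avila, Last, Shamis and Zhou \cite{ALSZ} proved that for $|\ln|\lambda||<2\beta/3$ the IDS of the AMO is not H\"older and $\Sigma$ is not homogeneous.

We determine the threshold. Call $E\in\Sigma$ \emph{$\eta$-subcritical} if $v$ is analytic near $\{|\Im x|\le\eta\}$ and the Lyapunov exponent at energy $E$ vanishes on every line $\Im x=y$ with $|y|\le\eta$.

\begin{theorem}\label{Th11}
Let $\beta<\infty$, and let $I$ be a compact interval such that each $E\in I\cap\Sigma$ is $\eta$-subcritical for some $\eta>\beta/\pi$. Then \eqref{H} holds for the intervals $J\subset I$.

In particular, if $v$ is analytic near $\{|\Im x|\le\beta/\pi\}$, there is $\lambda_0(v,\beta)>0$ such that \eqref{H} holds for all $J$ when $|\lambda|<\lambda_0$.
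\end{theorem}

For the AMO this gives \eqref{H} when $|\lambda|<e^{-2\beta}$. The next theorem decides every pair $(\lambda,\alpha)$.

\begin{theorem}\label{Th12}
For the AMO with any real $\lambda$ and any irrational $\alpha$, the estimate \eqref{H} holds if and only if
\begin{equation}\label{series}
\sum_{n\ge1}a_{n+1}^2|\lambda|^{q_n}<\infty .
\end{equation}
\end{theorem}

Across the threshold the H\"older exponent drops directly from $1/2$ to $0$.

\begin{theorem}\label{Th13}
Consider the AMO with $\lambda\ne0$.
\begin{itemize}
\item[(i)] If $|\ln|\lambda||>2\beta$, then $N$ is $1/2$-H\"older and $\Sigma$ is homogeneous.
\item[(ii)] If $|\ln|\lambda||<2\beta$, then $N$ is not H\"older with any exponent and $\Sigma$ is not homogeneous.
\end{itemize}
\end{theorem}

\begin{remark}
For $0<|\lambda|<1$, every energy in the spectrum of the AMO is $\eta$-subcritical with $2\pi\eta=-\ln|\lambda|$. So the condition $\eta>\beta/\pi$ in Theorem \ref{Th11} is optimal. Both cases of Theorem \ref{Th12} occur at $|\lambda|=e^{-2\beta}<1$: take $a_{n+1}=\lceil e^{\beta q_n}/n\rceil$ or $a_{n+1}=\lceil e^{\beta q_n}/\sqrt n\,\rceil$. When $|\lambda|=e^{-2\beta}$ and \eqref{series} fails, we do not determine the modulus of continuity of the IDS.
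\end{remark}

\subsection{The method and outline of the paper}

The proofs in \cite{AJ2,LY} go through localization estimates for the dual model. We work instead with the gaps of $\Sigma$. The \emph{height} of a gap is the supremum of the Lyapunov exponent on it. After the preliminaries in \S2, we bound the heights for arbitrary frequencies in \S3. In \S4 we bound them, losing only constant factors, at the scales where $q_{n+1}$ is exponentially large. In \S5 we deduce that $\Sigma$ fills at least half of each interval centered on it, up to a summable error. This yields \eqref{H}. The negative results are proved in \S6, at the top of the spectrum.

Several ideas come from earlier work. Section 3 adapts the two-step angle estimate of Avila \cite[\S4]{A3}, which assumes $\beta=0$. Our first step uses the avalanche principle and a choice of scale in the manner of \cite{GS,BJ}, and needs no arithmetic condition. Our second step is Avila's Brownian motion argument, written as a Carleman inequality. The averaging over rotations in Lemma \ref{rational} is from \cite{A2}. Controlling a reflectionless Green function by the sizes and distances of gaps goes back to Craig \cite{Cr}; see \cite{WZ} for recent work in this direction. The constant $2\beta$ is also the localization threshold at completely resonant phases, by results of Liu \cite{L1,L2}. We do not use those results, but \S6.2 exploits the same reflection symmetry.

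\section{Preliminaries}

Constants $C,c>0$ may depend on $\lambda,v,\alpha$ and on the interval and strip fixed below. We put $\|F\|_y=\sup_{|\Im x|\le y}\|F(x)\|$, and $R_\theta$ denotes the rotation by the angle $2\pi\theta$. Standard facts quoted without a reference can be found in \cite{DF}.

\subsection{Cocycles and Lyapunov exponents}

Let
\[
A(x)=A^E(x)=\begin{pmatrix}E-\lambda v(x)&-1\\1&0\end{pmatrix},\qquad A_m(x)=A(x+(m-1)\alpha)\cdots A(x).
\]
Put $L_m(E,y)=\frac1m\int_\T\ln\|A_m(x+iy)\|\,dx$, $L(E,y)=\inf_mL_m(E,y)$ and $L(E)=L(E,0)$. For real $E$ these functions are even and convex in $y$. We use the following facts.
\begin{itemize}
\item $L(E)$ is continuous \cite{BJ}. The cocycle is uniformly hyperbolic exactly when $E\notin\Sigma$.
\item $L(E,\cdot)$ is piecewise affine with slopes in $2\pi\Z$. If it is positive and affine near $y$, then $A(\cdot+iy)$ is uniformly hyperbolic \cite{A1}.
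\item For the AMO, $L(E,y)=\max\{L(E),\ln|\lambda|+2\pi|y|\}$, and $L=\max\{0,\ln|\lambda|\}$ on $\Sigma$ \cite{A1,BJ}.
\end{itemize}

In \S\S3--5 we fix $\eta>0$, with $v$ analytic near $\{|\Im x|\le\eta\}$, and an open interval $U$ of length at most $1$ that meets $\Sigma$. We assume
\begin{equation}\label{S}
L(E,y)=L(E)\qquad\text{for }E\in\overline U,\ |y|\le\eta,
\end{equation}
and put $h=2\pi\eta$. By the facts above, $L=0$ on $\Sigma\cap\overline U$.

For the AMO with $0<|\lambda|<1$, \eqref{S} holds for every $U$ with $h=-\ln|\lambda|$. In general, the quantization of slopes shows that
\begin{equation}\label{open}
L(E,\eta')<2\pi(\eta'-\eta)\quad\Longrightarrow\quad L(E,y)=L(E)\text{ for }|y|\le\eta .
\end{equation}
Since $L(\cdot,\eta')$ is upper semicontinuous, \eqref{S} holds near every $\eta'$-subcritical energy, for each $\eta<\eta'$.

\begin{lemma}\label{subexp}
For each $\kappa>0$ there are $r,C_\kappa>0$ with the following property. If $E\in\overline U$, $L(E)\le r$, $|\Im x|\le\eta$ and $\|M_j-A^E(x+j\alpha)\|\le r$ for $0\le j<m$, then $\|M_{m-1}\cdots M_0\|\le C_\kappa e^{\kappa m}$.
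\end{lemma}

\begin{proof}
For $E\in\Sigma\cap\overline U$, the uniform subadditive ergodic theorem \cite{Fu} and the maximum principle give $m_0$ with $\|A_{m_0}^E\|_\eta<e^{\kappa m_0}$. This bound survives small changes of the factors. Cover $\Sigma\cap\overline U$ by finitely many of the resulting neighborhoods. They contain every $E\in\overline U$ with $L(E)$ small enough.
\end{proof}

We shall also use a form of Jensen's formula. Let $g$ be $1$-periodic and holomorphic near $\{|\Im x|\le y\}$, with no real zeros and with winding number $k$ on $\T$. Then
\begin{equation}\label{jensen}
\max_\pm\int_\T\ln|g(x\pm iy)|\,dx\ge\int_\T\ln|g(x)|\,dx+2\pi|k|y .
\end{equation}

\subsection{Spectral measures, the IDS and gaps}

Let $\mu_x=\mu_x^{e_0}$ and $M_x(z)=\int(t-z)^{-1}d\mu_x(t)$. Then $dN=\int_\T\mu_x\,dx$, and we write $N(J)$ for the mass of $J$. The Thouless formula reads $L(z)=\int\ln|z-t|\,dN(t)$. The function $L$ is positive and harmonic off $\Sigma$. By the Combes--Thomas estimate, $L(z)\ge c|\Im z|$ for $|\Im z|\le1$.

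By a \emph{gap} we mean a component of $U\setminus\Sigma$. Its \emph{label} is the degree $k$ of the unstable direction $u:\T\to\R\mathbb P^1$, normalized so that $u$ turns by $\pi k$. By the gap labelling theorem, $N$ takes a constant value $N_k\equiv-k\alpha\pmod1$ on the gap, and different gaps have different labels and disjoint closures. We write $G_k$ for the gap with label $k$, and
\[
\ell_k=\sup_{G_k}L
\]
for its height. Only labels that occur are considered. As $L$ is continuous, $\ell_k\to0$ when $|k|\to\infty$.

\subsection{Aubry duality}

The dual of the AMO at phase $0$ is
\begin{equation}\label{dual}
(\hat H\psi)_k=\lambda(\psi_{k+1}+\psi_{k-1})+2\cos(2\pi k\alpha)\psi_k ,
\end{equation}
which is $\lambda$ times the AMO with coupling $1/\lambda$. It has the same spectrum and the same IDS as the AMO with coupling $\lambda$.

\subsection{Continued fractions}

Let $\Delta_n=\|q_n\alpha\|$, where $\|\cdot\|$ is the distance to $\Z$. Then
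\[
\frac1{2q_{n+1}}\le\Delta_n\le\frac1{q_{n+1}},\qquad a_{n+1}\le\frac1{q_n\Delta_n}\le4a_{n+1},\qquad \|k\alpha\|\ge\Delta_n\ \text{ for }0<|k|<q_{n+1}.
\]
The points $j\alpha$, $0\le j<q_n$, cut $\T$ into arcs of length at most $2/q_n$. The Denjoy--Koksma inequality states that $|\sum_{j<q_n}f(x+j\alpha)-q_n\int_\T f|\le\operatorname{Var}f$.

From now on $n$ is large and $p,q,\Delta$ stand for $p_n,q_n,\Delta_n$. The symbol $o(\cdot)$ refers to $n\to\infty$ and is uniform in energies and labels.

\section{Heights of gaps for arbitrary frequencies}

\begin{theorem}\label{Th31}
There is $c_0\in(0,h/16)$ such that, for all large $n$,
\[
\ell_k\le e^{-c_0q_n}\qquad\text{whenever }|k|\ge q_n/4 .
\]
\end{theorem}

Let $E$ lie in a gap. By \eqref{S}, $A(\cdot+iy)$ is uniformly hyperbolic for $|y|<\eta$. Its unstable and stable directions $u,s$ are holomorphic in this strip. Let $\Pi(x)$ be the projection onto $u(x)$ along $s(x)$, and let $d$ denote the sine of the angle between two directions. The function
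\[
\phi=\ln\|\Pi\|=-\ln d(u,s)
\]
is smooth, nonnegative, subharmonic and symmetric under $x\mapsto\bar x$. We begin with a rough bound.

\begin{lemma}\label{apriori}
There is $C$ such that, if $t\ge1$, $L(E)\ge e^{-t}$ and $q\ge Ct$, then $\phi\le qe^{Ct}$ on $|\Im x|\le\eta/2$.
\end{lemma}

\begin{proof}
Let $f_m=\frac1m\ln\|A_m\|$, a subharmonic function with $0\le f_m\le C$. For a large constant $C_1$ put
\[
K=\lceil C_1t\rceil,\quad\rho=\frac{\eta}{8K},\quad m_j=2^j\lceil C_1qe^t\rceil,\quad y_j=\eta-4j\rho\qquad(0\le j\le K).
\]
The numbers $L_{m_j}(E,y_j)$ are nonincreasing and lie in $[e^{-t},C]$. Hence two consecutive ones, with indices $j$ and $j+1$, have ratio at least $0.99$. Put $m=m_j\le qe^{Ct}$ and $\Lambda=L_m(E,y_j)$. Then
\[
0.99\Lambda\le L_{2m}(E,y)\le L_m(E,y)\le\Lambda\qquad\text{for }y\in[y_{j+1},y_j].
\]

By the Riesz representation, a nonnegative subharmonic function satisfies $\int_{D_\rho}|\nabla f|\le C\rho^{-1}\int_{D_{2\rho}}f$ for concentric discs of radii $\rho$ and $2\rho$. Let $I'$ be the middle quarter of $[y_{j+1},y_j]$. Covering $\T\times I'$ by such discs gives $\int_{\T\times I'}(|\nabla f_m|+|\nabla f_{2m}|)\le C\Lambda$. So on some line $\Im x=y\in I'$, both $f_m$ and $f_{2m}$ have variation at most $Ct\Lambda$. Both change by at most $C/m$ under $x\mapsto x+\alpha$. By the Denjoy--Koksma inequality, they differ from their means on this line by at most $Ct\Lambda/q+Cq/m\le\Lambda/100$. With $\mu=e^{m\Lambda}\ge e^{C_1q}$, we get on the whole line
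\[
\mu^{0.98}\le\|A_m\|\le\mu^{1.01},\qquad\|A_{2m}\|\ge\mu^{1.96}.
\]

Let $s_m(x)$ and $u_m(x)$ be the directions most contracted by $A_m(x)$ and by $A_m(x-m\alpha)^{-1}$, respectively. The singular value decomposition gives
\[
\mu^{-0.06}\le\frac{\|A_{2m}(x-m\alpha)\|}{\|A_m(x)\|\,\|A_m(x-m\alpha)\|}\le d(u_m(x),s_m(x))+C\mu^{-1.96}.
\]
So $A_m(x)$ maps the $\mu^{-1}$-neighborhood of $u_m(x)$ into that of $u_m(x+m\alpha)$. These invariant cones contain $u$. In the same way $d(s,s_m)\le\mu^{-1}$. Therefore $\phi\le\ln\mu\le Cm$ on the line $\Im x=y$, and by symmetry on $\Im x=-y$. Since $y\ge\eta/2$, the maximum principle finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th31}]
Put $t=c_0q$ with $c_0$ small. Suppose that $E\in G_k$, $|k|\ge q/4$ and $L(E)\ge e^{-t}$. Note that $L(E)\le\ell_k=o(1)$. On each horizontal line, with unit vectors representing $u$ and $s$,
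\[
2L(E)=\int(\ln\|Au\|-\ln\|As\|)\,dx\le C\max d(u,s).
\]
So each line contains a point where $\phi\le t+C$. We have $\Pi(x+j\alpha)=A_j(x)\Pi(x)A_j(x)^{-1}$. By Lemma \ref{subexp}, there is $T=t+o(q)$ such that $\phi\le T$ at the first $q$ points of the orbit of that point.

The function $w=\max(\phi-T,0)^3$ is $C^2$ and subharmonic. On each horizontal line it has a zero in every closed arc of length $2/q$. Put $\mathcal I(y)=\int_\T w(x+iy)^2dx$. Subharmonicity and Wirtinger's inequality give
\[
\mathcal I''\ge2\int w\,w_{yy}\ge-2\int w\,w_{xx}=2\int w_x^2\ge q^2\mathcal I .
\]
As $\mathcal I$ is even, $\mathcal I(y)/\cosh qy$ is nondecreasing for $y\ge0$. By Lemma \ref{apriori}, if $c_0$ is small,
\[
\mathcal I(\eta/4)\le2e^{-q\eta/4}q^6e^{Ct}\le1.
\]
Hence the mean of $\phi$ on $\Im x=\pm\eta/4$ is at most $T+1$.

Let $g=\Pi_{11}-\Pi_{22}+i(\Pi_{12}+\Pi_{21})$. For real $x$ write $\Pi=\xi\zeta^{\mathsf T}$, with real vectors $\xi\in u(x)$ and $\zeta$ satisfying $\xi\cdot\zeta=1$. Then $g=(\xi_1+i\xi_2)(\zeta_1+i\zeta_2)$, so $|g|\ge1$. The angle between $\xi$ and $\zeta$ is acute, so $g$ has winding number $k$. Now \eqref{jensen} gives
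\[
hq/16\le h|k|/4\le T+C=c_0q+o(q),
\]
which is impossible for $c_0<h/16$.
\end{proof}

\section{Heights of gaps at Liouville scales}

In this section $\beta<\infty$. Call $n$ a \emph{Liouville scale} if $q_{n+1}>e^{c_0q_n/4}$, and fix a large one. Every positive power of $\Delta$ is then exponentially small in $q$. Fix $\gamma\in(0,1/4)$, independent of $n$, with $\Delta^{2\gamma}\ge e^{-c_0q/2}$.

For the AMO with $h=-\ln|\lambda|$ put $\varepsilon=|\lambda|^q$. In the general case fix $h'\in(0,h)$ and put $\varepsilon=e^{-h'q}$. In both cases let
\[
\sigma=\sigma_n=\frac{\varepsilon}{(q\Delta)^2}+\frac1q .
\]
Finally, let $E_0\in U$ satisfy $L(E_0)\le e^{-c_0q}$.

\begin{theorem}\label{Th41}
Assume $\sigma_n\to0$. There are an integer $k_*$ with $|k_*|<2q/3$ and a number $\tau\in[\sigma,C\sqrt\sigma]$, equal to $\sigma$ if $|k_*|\le q/3$, with the following property. Suppose that
\[
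E\in G_k,\qquad|E-E_0|\le\Delta^{2\gamma},\qquad|k|<q_{n+1}/4,\qquad L(E)>\Delta^{3/2}.
\]
Then $k=k_*+mq$ for an integer $m$, and
\begin{equation}\label{heights}
L(E)\le\frac{C\tau\Delta}{|m|}\quad\text{if }m\ne0,\qquad\min(L(E),\Delta)\le\frac{C\sigma\Delta}{\tau}\quad\text{if }m=0 .
\end{equation}
\end{theorem}

The proof takes four lemmas, none of which assumes $\sigma_n\to0$. All matrix functions in them are real on $\R$.

\subsection{A normal form}

\begin{lemma}\label{rational}
There is $\theta\in\frac1{2q}\Z$ with the following property. Fix $0<y'<y\le\eta$. To each $1$-periodic holomorphic $\mathrm{SL}_2$-valued $\tilde A$ with $\|\tilde A-A^{E_0}\|_y\le\Delta^\gamma$ one can assign $1$-periodic functions $B$ and $Z$, with values in $\mathrm{SL}_2$ and $\mathfrak{sl}_2$, such that
\begin{equation}\label{equiv}
B(x+p/q)^{-1}\tilde A(x)B(x)=R_\theta e^{Z(x)},\qquad Z(x+p/q)=R_\theta Z(x)R_{-\theta}.
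\end{equation}
They satisfy $\|B\|_{y'}+\|Z\|_{y'}\le e^{o(q)}$. The assignment does not depend on $y,y'$, and it is Lipschitz from $\|\cdot\|_y$ to $\|\cdot\|_{y'}$ with constant $e^{o(q)}$.
\end{lemma}

\begin{proof}
Let $\tilde A_j$ denote the iterates over the rotation by $p/q$. By Lemma \ref{subexp} and telescoping, for $j\le q$ they are bounded by $e^{o(q)}$ and are $e^{o(q)}$-Lipschitz in $\tilde A$. We use twice that a $1/q$-periodic function of size $e^{o(q)}$ on a strip is exponentially close to its mean on any smaller strip.

Choose $\varsigma=\pm1$ so that $t=\varsigma\tr\tilde A_q$ has nonnegative mean when $\tilde A=A^{E_0}$. For every admissible $\tilde A$, the function $t$ is $1/q$-periodic, so $\Re t\ge-o(1)$ on a smaller strip. Write $t=2\cosh\nu$ with $|\Im\nu|<\pi$, and put
\[
X=\frac{\nu}{q\sinh\nu}\Big(\varsigma\tilde A_q-\frac t2\Big),\qquad\text{so that}\qquad e^{\pm jX}=\cosh\frac{j\nu}q\pm\frac{\sinh(j\nu/q)}{\sinh\nu}\Big(\varsigma\tilde A_q-\frac t2\Big).
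\]
The scalar coefficients are holomorphic in $t\in\C\setminus(-\infty,-2]$. They are $O(1+|t|)$ for $\Re t\ge-1$ and $0\le j\le q$. Hence $X$ and $e^{-jX}$ are bounded by $e^{o(q)}$ and are $e^{o(q)}$-Lipschitz in $\tilde A$.

We have $e^{qX}=\varsigma\tilde A_q$ and $X(x+p/q)\tilde A(x)=\tilde A(x)X(x)$. So $D=\tilde Ae^{-X}$ has iterates $D_j=\tilde A_je^{-jX}$, and $D_q=\varsigma I$. For each of the $q$ values $\theta\in\T$ with $R_{q\theta}=\varsigma I$, let
\[
W_\theta=\sum_{j=0}^{q-1}D_j^{-1}R_{j\theta}.
\]
The summand is $q$-periodic in $j$, whence $D(x)W_\theta(x)=W_\theta(x+p/q)R_\theta$. In particular $\det W_\theta$ is $1/q$-periodic.

The determinant is a quadratic form invariant under right multiplication by rotations, and $\sum_\theta R_{j\theta}=0$ for $0<|j|<q$. So the cross terms cancel in $\sum_\theta\det W_\theta$, and this sum equals $q^2$. Fix $\theta$ such that $\det W_\theta$ has mean at least $q$ when $\tilde A=A^{E_0}$. Then $\Re\det W_\theta\ge1$ on $|\Im x|\le y'$ for every admissible $\tilde A$. Take $B=W_\theta/\sqrt{\det W_\theta}$ and $Z=B^{-1}XB$.
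\end{proof}

Let $Z^0$ be the function assigned to $A^{E_0}$. Let $\mathcal R$ be the residue class modulo $q$ of the integers $l$ with $lp/q\equiv2\theta\pmod1$. We write $\osc F$ for the diameter of the range of $F$ on $|\Im x|\le1/q$.

\begin{lemma}\label{normal}
Let $l\in\mathcal R$ with $|l|\le q$, and let $E$ be real with $|E-E_0|\le\Delta^{2\gamma}$. There are $\Psi:\T\to\mathrm{PSL}(2,\R)$ and a $1/q$-periodic function $F$ such that
\begin{equation}\label{model}
\Psi(x+\alpha)^{-1}A^E(x)\Psi(x)=\pm e^{F(x)}+O(\Delta^{10}),\qquad x\in\R .
\end{equation}
Moreover:
\begin{itemize}
\item[(a)] $\|\Psi\|_0+\|\Psi'\|_0\le e^{o(q)}$. The degree $k_*$ of $\Psi e_1:\T\to\R\mathbb P^1$, where $e_1=(1,0)$, equals $l+o(q)$ and is independent of $E$.
\item[(b)] $F=R_{-lx/2}ZR_{lx/2}$, where $Z$ satisfies the second identity in \eqref{equiv} and $\|Z-Z^0\|_y\le\Delta^{2\gamma}e^{o(q)}$ for each fixed $y<\eta$.
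\item[(c)] $\osc\det F\le C\varepsilon/q^2$, and $-o(1)\le\det F\le(\pi/2+o(1))^2/q^2$ on $\R$. For the AMO, $\max_\R|\det F|\ge\varepsilon e^{-o(q)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $\tilde A$, take $B$ from Lemma \ref{rational}, put $\Psi=BR_{lx/2}$, and define
\[
(\mathcal T\tilde A)(x)=\Psi(x+p/q)\Psi(x+\alpha)^{-1}A^E(x).
\]
Then
\[
\mathcal T\tilde A-A^E=\big[B(x+p/q)R_{l(p/q-\alpha)/2}-B(x+\alpha)\big]B(x+\alpha)^{-1}A^E(x).
\]
The bracket is linear in $B$, with norm $O(\Delta)$ after any fixed loss of strip. The matrix $B^{-1}$ is also linear in $B$. So, with such a loss, $\mathcal T\tilde A$ is within $\Delta e^{o(q)}$ of $A^E$, and $\mathcal T$ has Lipschitz constant $\Delta e^{o(q)}$.

Take $\tilde A=\mathcal T^{10}A^E$. Then $\|\tilde A-A^E\|_y\le\Delta e^{o(q)}$ and $\|\mathcal T\tilde A-\tilde A\|_y\le\Delta^{11}e^{o(q)}$ for each fixed $y<\eta$. Since $R_{\theta-lp/2q}=\pm I$, \eqref{equiv} shows that $F=R_{-lx/2}ZR_{lx/2}$ is $1/q$-periodic and that $\Psi(x+p/q)^{-1}\tilde A(x)\Psi(x)=\pm e^{F(x)}$. This proves \eqref{model} and (b).

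On $\R$ we have $|B_{11}+iB_{21}|\ge e^{-o(q)}$. By \eqref{jensen}, this function has winding number $o(q)$. That number is independent of $E$, because $B$ is exponentially close to the function assigned to $A^{E_0}$. This proves (a).

With the notation of the previous proof, $\det F=-\nu^2/q^2$. The bounds on $\R$ follow from $-o(1)\le t\le e^{o(q)}$. The Fourier series of $t$ gives $\osc t\le e^{-hq+o(q)}$, which is at most $\varepsilon$ in the general case.

For the AMO, the trace belonging to $A^E$ is a $1/q$-periodic trigonometric polynomial of degree $q$. Its top coefficient shows that it is a constant plus $\pm2\varepsilon\cos2\pi qx$; this is Chambers' formula. Passing from $A^E$ to $\tilde A$ adds a $1/q$-periodic function of size $\Delta e^{o(q)}$ on each strip with $y<\eta$. The oscillation of that function is at most $\Delta e^{-hq+o(q)}=o(\varepsilon)$.

Finally, $d(\nu^2)/dt=\nu/\sinh\nu$ is bounded on $\Re t\ge-1$ and is at least $e^{-o(q)}$ on $[-1,e^{o(q)}]$. This proves (c).
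\end{proof}

\begin{lemma}\label{rescale}
Let $x_0\in\R$ and $\rho=\max(\Delta/10,|\det F(x_0)|^{1/2})$. After a conjugation by a constant real matrix of determinant $1$ and norm at most $\Delta^{-1}$, we have
\[
F(x_0)=\begin{pmatrix}0&b\\b'&0\end{pmatrix},\qquad|b|,|b'|\le\rho,
\]
and the error in \eqref{model} is $O(\Delta^8)$. In terms of the original $F$, the new oscillation is at most
\[
C\osc F+C\rho^{-1}\big((\osc F)^2+\osc\det F\big).
\]
\end{lemma}

\begin{proof}
A rotation makes $F(x_0)$ off-diagonal with $|b'|\le|b|$, and then $|b'|\le\rho$. If $|b|>\rho$, a diagonal conjugation multiplies the upper right entry by $\rho/|b|$ and the lower left entry by $|b|/\rho$. With $Y=F-F(x_0)$, the entry that grows is controlled by the identity
\[
bY_{21}=\det Y-b'Y_{12}-(\det F-\det F(x_0)).\qedhere
\]
\end{proof}

Let $\Omega=R_{1/4}$, the generator of rotations.

\begin{lemma}\label{elliptic}
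Suppose \eqref{model} holds with error $O(\Delta^8)$ and $F=\omega\Omega+Y$, where $\omega\in\R$ and $\|Y\|_{1/q}=o(|\omega|)$. Then $L(E)\le C\Delta\|Y\|_{1/q}/|\omega|+C\Delta^8$.
\end{lemma}

\begin{proof}
There is $Q(x)\in\mathrm{SL}(2,\R)$ near $I$, a smooth function of $F(x)/\omega$, such that $Q^{-1}FQ\in\R\Omega$. It is $1/q$-periodic and $\|Q'\|_0\le Cq\|Y\|_{1/q}/|\omega|$. Since $|\alpha-p/q|=\Delta/q$, the matrix $Q(x+\alpha)^{-1}e^{F(x)}Q(x)$ is within $C\Delta\|Y\|_{1/q}/|\omega|$ of a rotation.
\end{proof}

The label can be read from the normal form. Let $E\in G_k$, and let $\vartheta:\R\to\R$ be a continuous angle of the unstable direction of the conjugated cocycle. Then $\vartheta(x+1)=\vartheta(x)+\pi(k-k_*)$. Suppose $\|F\|_0=o(1)$, and let $\Theta(x)$ be the small angle through which that cocycle turns this direction. For a constant integer $j_0$,
\begin{equation}\label{turn}
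\vartheta(x+\alpha)-\vartheta(x)=\pi j_0+\Theta(x),\qquad\text{hence}\qquad\pi\|(k-k_*)\alpha\|=\Big|\int_\T\Theta\Big| .
\end{equation}

We also need the Fourier expansion of $Z$. On $\R$ write
\[
Z=\sa\,\Omega+\begin{pmatrix}\Re\sff&\Im\sff\\\Im\sff&-\Re\sff\end{pmatrix},\qquad\det Z=\sa^2-|\sff|^2 ,
\]
and define $\sa^0,\sff^0$ from $Z^0$ in the same way. By \eqref{equiv}, the frequencies of $\sa$ lie in $q\Z$ and those of $\sff$ lie in $\mathcal R$. Passing from $Z$ to $F$ multiplies $\sff$ by $e^{-2\pi ilx}$. Letting $y$ tend to $\eta$ slowly with $n$, we obtain
\begin{equation}\label{fourier}
|\hat\sa(j)|+|\hat\sff(j)|\le e^{-h|j|+o(q+|j|)}.
\end{equation}
The same bound holds for $Z^0$, and it holds with an extra factor $\Delta^{2\gamma}$ for $Z-Z^0$.

\subsection{Proof of Theorem \ref{Th41}}

\emph{Step 1: choice of $k_*$ and $\tau$.} Choose $l_0,l_1\in\mathcal R$ with $|l_0-l_1|=|l_0|+|l_1|=q$ and $|l_0|\le|l_1|$. All other elements of $\mathcal R$ have modulus at least $q$. Put $f_i=\widehat{\sff^0}(l_i)$.

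Since $\sigma\le1$, we have $e^{-hq}\le(q\Delta)^2$. So by \eqref{fourier}, whether we take $l=l_0$ or $l=l_1$, the modes other than $\hat\sa(0)$, $\hat\sff(l_0)$, $\hat\sff(l_1)$ contribute at most $\Delta^2e^{o(q)}$ to $\|F\|_{1/q}$. Also $\hat\sff(l_1)=f_1+O(\Delta^{1+\gamma})$. We shall arrange that
\begin{equation}\label{osc}
\osc F\le C\tau\Delta .
\end{equation}
The integer $k_*$ will be the degree in Lemma \ref{normal}(a).

If $|f_1|\le\Delta/q$, take $l=l_0$ and $\tau=\sigma$. Then \eqref{osc} holds.

If $|f_1|>\Delta/q$, then \eqref{fourier} forces $|l_1|=q/2+o(q)$, and hence $|l_0|=q/2+o(q)$. So $|f_i|\le\Delta e^{o(q)}$ and $\hat\sff(l_i)=f_i+O(\Delta^{1+\gamma})$ for both $i$. Exchange the indices if necessary so that $|f_0|\ge|f_1|$, and take $l=l_0$. Then $|k_*|=q/2+o(q)$. There are two subcases.

If $|\widehat{\sa^0}(0)|>\Delta^\gamma$, Lemma \ref{elliptic} gives $L(E)\le\Delta^{2-\gamma}e^{o(q)}<\Delta^{3/2}$ whenever $|E-E_0|\le\Delta^{2\gamma}$. There is then nothing to prove.

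Otherwise, the Fourier coefficient of $\det F$ at $l_1-l_0=\pm q$ is $-f_1\bar f_0+O(\Delta^{2+\gamma}e^{o(q)})$. By Lemma \ref{normal}(c),
\[
|f_0||f_1|\le C\sigma\Delta^2 .
\]
Take $\tau=\max(\sigma,|f_1|/\Delta)\le C\sqrt\sigma$. Again \eqref{osc} holds.

The second bound in \eqref{heights} is trivial if $\tau=\sigma$. If $\tau>\sigma$, then $\|e^F\|\le e^{|\sff|}$ and \eqref{model} give $L(E)\le C|f_0|\le C\sigma\Delta/\tau$.

\emph{Step 2: the other labels.} Apply Lemma \ref{rescale} with $x_0=0$. Since $\tau^2\le C\sigma\le C\tau$ and $\osc\det F\le C\sigma\Delta^2$, the bound \eqref{osc} persists. Thus $\osc F=o(\rho)$, and $\rho=o(1)$ by Lemma \ref{normal}(c).

If $\rho=\Delta/10$, then \eqref{turn} gives $\|(k-k_*)\alpha\|<\Delta$. As $|k-k_*|<q_{n+1}$, we get $k=k_*$.

If $\rho>\Delta/10$, then $|b|=|b'|=\rho$. When $b=b'$, the conjugated cocycle maps a fixed quadrant of directions strictly into itself. Its unstable direction then has degree zero, and again $k=k_*$.

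When $b=-b'$, \eqref{turn} and Lemma \ref{normal}(c) give
\[
\|(k-k_*)\alpha\|=(1+o(1))\frac\rho\pi\le\frac{1/2+o(1)}q .
\]
We also have $|k-k_*||\alpha-p/q|\le(1/4+o(1))/q$. Hence $\|(k-k_*)p/q\|<1/q$, so $k=k_*+mq$ and $|m|\Delta=(1+o(1))\rho/\pi$. Lemma \ref{elliptic} gives $L(E)\le C\tau\Delta/|m|+C\Delta^8$. The last term can be dropped because $L(E)>\Delta^{3/2}$. \qed

\section{Proof of Theorem \ref{Th11}}

We keep the notation of \S4. Let $E\in\Sigma$ and $0<r_1\le1$ satisfy $(E-r_1,E+r_1)\subset U$. Constants may depend on $r_1$ but not on $E$. Put
\[
D(r)=r^{-1}|(E-r,E+r)\setminus\Sigma| .
\]

\begin{theorem}\label{Th51}
If $\sum_n\sigma_n<\infty$, then $\displaystyle\int_0^{r_1}\max(D(r)-1,0)\,\frac{dr}r\le C$.
\end{theorem}

We first derive the positive results from this, using the next lemma.

\begin{lemma}\label{green}
If $L=0$ on $\Sigma\cap(E-r_1,E+r_1)$, then for all $x$ and all $0<\delta<r_1$,
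\[
\ln|M_x(E+i\delta)|\le C+\frac12\int_\delta^{r_1}D(r)\,\frac{dr}r .
\]
\end{lemma}

\begin{proof}
By continuity it suffices to treat almost every $x$. Let $\xi(t)=\frac1\pi\arg M_x(t+i0)\in[0,1]$. By Kotani theory \cite{S1,DF}, for almost every $x$ we have $\xi=1/2$ almost everywhere on $\{L=0\}$. The exponential representation of Herglotz functions gives
\[
\ln\Big|\frac{M_x(E+i\delta)}{M_x(E+ir_1)}\Big|=\int\Big(\xi(E+s)-\frac12\Big)\Big(\frac s{s^2+\delta^2}-\frac s{s^2+r_1^2}\Big)ds ,
\]
since the kernel is odd and integrable. The ranges $|s|<\delta$ and $|s|>r_1$ contribute $O(1)$. The rest contributes at most $\frac12\int_\delta^{r_1}r^{-1}d(rD(r))$. Integrate by parts, and use $D\le2$ and $|M_x(E+ir_1)|\le1/r_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th11} and of sufficiency in Theorem \ref{Th12}]
In Theorem \ref{Th11}, each point of $I\cap\Sigma$ has a neighborhood $U$ on which \eqref{S} holds with $h>2\beta$. Taking $2\beta<h'<h$ makes $\sum\sigma_n$ finite. In Theorem \ref{Th12} we may assume $\lambda\ne0$. Then \eqref{series} implies $|\lambda|<1$, $\beta<\infty$ and $\sum\sigma_n<\infty$.

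In both cases Theorem \ref{Th51} and Lemma \ref{green} give $|M_x(E+i\delta)|\le C\delta^{-1/2}$. Therefore
\[
\mu_x([E-\delta,E+\delta])\le2\delta\,\Im M_x(E+i\delta)\le C\delta^{1/2}.
\]
By compactness, \eqref{H} follows for $f=e_0$. As in \cite{AJ2}, the general case follows from $\mu_x^f(J)^{1/2}\le\sum_j|f_j|\,\mu_{x+j\alpha}(J)^{1/2}$.

For the last assertion of Theorem \ref{Th11}, choose $\beta/\pi<\eta<\eta'$ inside the domain of $v$. Fix $m$ such that, for $\lambda=0$, $\frac1m\ln\|A_m^E\|<\pi(\eta'-\eta)$ on $[-2,2]$. For small $\lambda$, uniformly in $\alpha$, the hypothesis of \eqref{open} then holds on $\Sigma$. So every $E\in\Sigma$ is $\eta$-subcritical.
\end{proof}

\begin{corollary}\label{homog}
For the AMO, \eqref{series} implies that $N$ is $1/2$-H\"older and $\Sigma$ is homogeneous. In particular, Theorem \ref{Th13}(i) holds.
\end{corollary}

\begin{proof}
The first claim follows by averaging over $x$. If $|\Sigma\cap(E-r,E+r)|\le\kappa r$ with $r\le r_1$ and $\kappa<1/2$, then $D\ge3/2$ on $[2\kappa r,r]$. So Theorem \ref{Th51} bounds $\kappa$ from below. The case $|\lambda|>e^{2\beta}$ follows by duality.
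\end{proof}

\subsection{Lengths and heights}

\begin{lemma}\label{length}
(a) For an interval $J\subset U$, $|J|\le C(\sup_JL+N(J))$.

(b) If $r>0$ and $\dist(E,G_k)\le r$, then $\min(1,|G_k|/r)\le C\ell_k/N([E-r,E+r])$.
\end{lemma}

\begin{proof}
(a) Let $r=|J|/4$. The mean of $L$ on the circle $|z-E'|=r$ is at least $cr$. By the Thouless formula it equals $L(E')+\int\ln^+(r/|E'-t|)\,dN(t)$. Average over $E'$ in the middle half of $J$.

(b) Let $\rho=\frac12\min(|G_k|,r)$, and take $E'\in G_k$ at distance $\rho$ from the endpoint nearest to $E$. Harnack's inequality, first in the upper half-plane and then in the disc $|z-E'|<\rho$, gives
\[
L(E'+ir)\le\frac{2r}\rho L(E'+i\rho/2)\le\frac{6r}\rho\ell_k .
\]
On the other hand,
\[
L(E'+ir)\ge L(E'+ir)-L(E')=\frac12\int\ln\Big(1+\frac{r^2}{(t-E')^2}\Big)dN(t)\ge cN([E-r,E+r]).\qedhere
\]
\end{proof}

At a Liouville scale, call a label $k$ \emph{negligible} if $\ell_k\le\Delta^{3/2}$.

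\begin{lemma}\label{class}
Assume $\sigma_n\to0$ and let $n$ be a large Liouville scale.

(a) If $q\le|k|<q_{n+1}/4$ and $k$ is not negligible, then $\ell_k\le C\Delta q/|k|$.

(b) Let $\mathcal K$ be the set of non-negligible labels $|k|\le q^5$ in one residue class modulo $q$. There are $k_*$ in this class and $\tau\in[\sigma,C\sqrt\sigma]$ such that \eqref{heights} holds, with $\ell_k$ in place of $L(E)$, for all $k=k_*+mq\in\mathcal K$.
\end{lemma}

\begin{proof}
By Theorem \ref{Th31}, any point of a gap with $|k|\ge q/4$ can serve as $E_0=E$ in Theorem \ref{Th41}. This gives (a), since $|m|q\ge|k|/3$.

For (b), let $j$ represent the class, with $|j|\le q/2$. Suppose first that $|j|\le q/3$. Then $j$ is the only element of the class with modulus less than $2q/3$. So Theorem \ref{Th41}, applied separately to each $k\in\mathcal K\setminus\{j\}$, gives the claim with $k_*=j$ and $\tau=\sigma$. The bound for $k=j$ is trivial.

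Now suppose that $|j|>q/3$, and let $J$ be the convex hull of the gaps with labels in $\mathcal K$. Since $jp/q\notin\Z$, on all of $J$ the function $N$ stays within $q^4\Delta$ of the fractional part of $-jp/q$. A gap with $|k|<q/4$ that met $J$ would have $k\equiv j\pmod q$, which is impossible. Hence $L\le e^{-c_0q}$ on $J$. By Lemma \ref{length}(a), $|J|\le C(e^{-c_0q}+q^4\Delta)\le\Delta^{2\gamma}$. A single application of Theorem \ref{Th41}, with $E_0\in J$, now covers all of $\mathcal K$.
\end{proof}

\subsection{Proof of Theorem \ref{Th51}}

For distinct labels $j,k$, let $d_{jk}$ be the diameter of $\{N(E),N_j,N_k\}$, and put
\[
T_{jk}=\min(1,\ell_j/d_{jk})\min(1,\ell_k/d_{jk}).
\]
Let $S_n$ be the sum of $T_{jk}$ over the pairs with $|j|\le|k|$ and $q_n/4\le|k|<q_{n+1}/4$. We claim that, for large $n$,
\begin{equation}\label{block}
S_n\le C(\sigma_n+q_n^{-1/2}).
\end{equation}

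The values $N_k$ with $|k|<q_{n+1}/4$ are $\Delta$-separated. If $n$ is not a Liouville scale, Theorem \ref{Th31} gives $\ell_k\le q_{n+1}^{-4}$ for $|k|\ge q/4$. Then $S_n\le q_{n+1}^{-2}/\Delta\le2/q_{n+1}$.

Let $n$ be a Liouville scale. For $|k|<q_{n+1}/4$ put
\[
z_k=\frac{\Delta}{\max(\Delta,|N(E)-N_k|)},\qquad w_k=\min\Big(1,\frac{z_k\ell_k}\Delta\Big).
\]
Then $T_{jk}\le w_jw_k$. By separation, $\sum z_k^2\le C$ and $\sum z_k\le C\ln(1/\Delta)\le Cq$. So the negligible labels contribute at most $Cq\Delta^{1/2}$ to $\sum w_k$. By Lemma \ref{class}(a) and the Cauchy--Schwarz inequality, the other labels with $|k|\ge R\ge q$ contribute at most $Cq/\sqrt R$. In particular $\sum w_k\le Cq$. We split the pairs into three groups.
\begin{itemize}
\item The pairs with a negligible member or with $|k|>q^5$ contribute at most $Cq(q\Delta^{1/2}+q^{-3/2})\le Cq^{-1/2}$.
\item Among the remaining pairs, those with $d_{jk}\ge1/(5q)$ contribute at most $Cq^{11}e^{-c_0q}$, by Theorem \ref{Th31}.
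\item In the pairs that are left, $N_j$ and $N_k$ are within $1/(5q)$ of $N(E)$. Labels of modulus at most $q^5$ from different residue classes have values of $N$ at least $1/(2q)$ apart. So all these labels lie in a single set $\mathcal K$ of Lemma \ref{class}(b). By the Cauchy--Schwarz inequality, $\sum_{k\in\mathcal K\setminus\{k_*\}}w_k\le C\tau$. If $k_*\in\mathcal K$, then $w_{k_*}\le C\sigma/\tau$. These pairs therefore contribute at most $C(\sigma+\tau^2)\le C\sigma$.
\end{itemize}
This proves \eqref{block}.

Now let $g_k(r)=r^{-1}|G_k\cap(E-r,E+r)|$. Since $E\in\Sigma$, we have $g_k(r)\le\min(1,|G_k|/r)$. For numbers in $[0,1]$, Bonferroni's inequality gives
\[
D(r)=\sum_kg_k(r)\le1+\sum_{j<k}g_j(r)g_k(r).
\]
The product $g_jg_k$ vanishes for $r\le r_{jk}$, where
\[
r_{jk}=\max(\dist(E,G_j),\dist(E,G_k))\ge\tfrac12\dist(G_j,G_k)>0.
\]
So any fixed finite set of pairs contributes a bounded amount to the integral in the theorem.

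By \eqref{block}, $T_{jk}$ is small outside such a set. Then one of its factors, say $\ell_k/d_{jk}$, is small. We have $N([E-r_{jk},E+r_{jk}])\ge d_{jk}$, so Lemma \ref{length}(b) gives $|G_k|/r_{jk}\le C\ell_k/d_{jk}$. Applying the same lemma to $G_j$, we get
\[
\int_0^{r_1}g_jg_k\,\frac{dr}r\le\min\Big(1,\frac{|G_j|}{r_{jk}}\Big)\frac{|G_k|}{r_{jk}}\le CT_{jk}.
\]
Summing \eqref{block} over $n$ completes the proof. \qed

\section{Proof of Theorems \ref{Th12} and \ref{Th13}}

Only the negative statements remain. We consider the AMO, and after shifting $x$ by $1/2$ we may take $\lambda>0$. If $\lambda>1$, then $L>0$ on $\Sigma$. Almost every $\mu_x$ is then carried by a set of zero capacity, and so of zero Hausdorff dimension \cite{S2}. Thus \eqref{H} and \eqref{series} both fail. Theorem \ref{Th13} is invariant under duality. We may therefore assume $0<\lambda\le1$.

Let $E_+=\max\Sigma$, so that $L(E_+)=0$. Let $P_m(x,E)$ be the determinant of the restriction of $E-H_{\lambda v,\alpha,x}$ to $[1,m]$. It is positive and nondecreasing in $E\ge E_+$.

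For $E>E_+$ put $g(x)=-M_x(E)>0$ and $g_j=g(x+j\alpha)$. There are positive solutions $u^\pm$, decaying at $\pm\infty$, with Wronskian $1$ and $u_j^+u_j^-=g_j$. Write $u_j^\pm=\sqrt{g_j}\,e^{\mp s_j}$. The Wronskian condition says that $s_{j+1}-s_j=\chi(x+j\alpha)$, where
\begin{equation}\label{chi}
2\sinh\chi(x)=(g_0g_1)^{-1/2}.
\end{equation}
Hence $\chi>0$ and $\int_\T\chi=L(E)$. Moreover,
\begin{equation}\label{det}
P_{m-1}(x,E)=u_m^-u_0^+-u_m^+u_0^-=2\sqrt{g_0g_m}\,\sinh\sum_{j=0}^{m-1}\chi(x+j\alpha).
\end{equation}

\subsection{Proof of Theorem \ref{Th13}(ii)}

\begin{lemma}\label{poly}
If $N$ is H\"older continuous, then $\|A_m^{E_+}\|_0\le Cm^C$.
\end{lemma}

\begin{proof}
By the Thouless formula, $L(E)\le C(E-E_+)^c$ for $E>E_+$. Choose $E>E_+$ with $L(E)=m^{-2}$. Then $g\le(E-E_+)^{-1}\le Cm^C$. The sum in \eqref{det} is at most $10$ outside a set of measure $1/(10m)$. By Bernstein's inequality, the trigonometric polynomial $P_{m-1}(\cdot,E)$ is at least half its maximum on an arc of length $1/(2\pi m)$. Hence $0<P_{m-1}(x,E_+)\le P_{m-1}(x,E)\le Cm^C$ for all $x$. Up to sign, the entries of $A_m^{E_+}$ are such determinants.
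\end{proof}

Suppose that $N$ is H\"older continuous and $|\ln\lambda|<2\beta$. The cases $\lambda=1$ and $\beta=\infty$ are excluded by the result of \cite{ALSZ} quoted in \S1. So let $\beta<\infty$ and $e^{-2\beta}<\lambda<1$, and take $U\ni E_+$. There are $c_1>0$ and infinitely many $n$ with
\[
\sqrt\varepsilon=\lambda^{q/2}\ge e^{3c_1q}\Delta .
\]
The large ones are Liouville scales.

Apply Lemma \ref{normal} with $E=E_0=E_+$ and $|l|\le q/2$. By \eqref{fourier}, $\osc F\le\sqrt\varepsilon\,e^{o(q)}$. Then apply Lemma \ref{rescale} at a point $x_0$ where $|\det F|$ is largest. By Lemma \ref{normal}(c), we obtain
\[
|b|=|b'|=\rho\ge\sqrt\varepsilon\,e^{-o(q)},\qquad\osc F\le\sqrt\varepsilon\,e^{o(q)},\qquad\|F\|_0=o(1).
\]
Let $K=\lfloor e^{-c_1q}/\Delta\rfloor$, so that $K\rho\ge e^{c_1q}$. For $0\le j<K$, the point $j\alpha$ is within $e^{-c_1q}/q$ of $\frac1q\Z$. By Cauchy's estimate,
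\[
F(x_0+j\alpha)=F(x_0)+o(\rho),\qquad0\le j<K .
\]

Suppose $b=-b'$. Take $E>E_+$ so close to $E_+$ that the normal form, with the same $\Psi$ and $F$, is valid at $E$. The unstable direction of $A^E$ stays in the positive quadrant, so $k=0$. By Lemma \ref{normal}(a), the periodic function $\vartheta(x)+\pi k_*x$ varies by at most $e^{o(q)}$; the constant conjugation changes angles only by a bounded amount. Summing the first identity of \eqref{turn} over our $K$ points gives
\[
-\pi k_*K\alpha+O(e^{o(q)})=\pi j_0K\pm(1+o(1))K\rho .
\]
Hence $0<\|k_*\alpha\|=(1+o(1))\rho/\pi\le(1/2+o(1))/q$. This is impossible, because $|k_*|<q$.

So $b=b'$. After a conjugation by $\operatorname{diag}(1,-1)$ if needed, and up to sign, our $K$ matrices have positive entries and column sums at least $1+\rho/2$. Undoing the conjugations,
\[
\|A_K^{E_+}(x_0)\|\ge\Delta^3(1+\rho/2)^K\ge\Delta^3\exp(e^{c_1q}/3).
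\]
Since $K\le1/\Delta\le e^{Cq}$, this contradicts Lemma \ref{poly}.

Finally, if $\Sigma$ were homogeneous, we would have $D\le2-c$ for all $E\in\Sigma$. Lemma \ref{green}, whose proof does not use \eqref{S}, would give $|M_x(E+i\delta)|\le C\delta^{-1+c/2}$. Then $N$ would be H\"older continuous. \qed

\subsection{Necessity in Theorem \ref{Th12}}

\begin{lemma}\label{ground}
Assume \eqref{H}. There is a continuous $\varphi>0$ on $\T$ with
\begin{equation}\label{gs}
\varphi(x+\alpha)+\varphi(x-\alpha)+2\lambda\cos(2\pi x)\varphi(x)=E_+\varphi(x).
\end{equation}
Its Fourier coefficients $\psi_k$ are positive, even in $k$ and summable, and $\hat H\psi=E_+\psi$. Moreover $\lambda<1$.
\end{lemma}

\begin{proof}
Let $E=E_++r$ with $0<r<1$. By \eqref{H}, $c\le g\le Cr^{-1/2}$. Since $L'(E)=\int_\T g$, we get $\int_\T\chi=L(E)\le Cr^{1/2}$. By \eqref{chi}, $\chi\le C$. The functions $\varphi_r=r^{1/4}\sqrt g$ are uniformly bounded, and the equation for $u^-$ reads
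\[
e^{\chi(x)}\varphi_r(x+\alpha)+e^{-\chi(x-\alpha)}\varphi_r(x-\alpha)+2\lambda\cos(2\pi x)\varphi_r(x)=E\varphi_r(x).
\]
By \eqref{chi}, $\int_\T(\varphi_r(x)\varphi_r(x+\alpha))^{-1}dx\le C$. Jensen's inequality gives $\int\ln\varphi_r\ge-C$, and hence $\int\varphi_r\ge c$. So a weak-$*$ limit point as $r\to0$ is a nonzero bounded solution $\varphi\ge0$ of \eqref{gs}.

Its Fourier coefficients form an eigenvector $\psi\in\ell^2$ of \eqref{dual} at the top of the spectrum, with $\psi_0>0$. Such an eigenvalue is simple, and $|\psi|$ also maximizes the quadratic form. So $\psi$ is positive and even. The Fej\'er means at $0$ give $\sum\psi_k\le\|\varphi\|_\infty$. Thus $\varphi$ is continuous. By \eqref{gs} its zero set is invariant under $x\mapsto x\pm\alpha$, so it is empty.

If $\lambda=1$, the sequences $\psi_k$ and $\varphi(k\alpha)$ solve the same equation. Their Wronskian is constant and tends to zero, so they are proportional. This is impossible, as $\min\varphi>0$. (Compare Delyon \cite{De}.)
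\end{proof}

Assume \eqref{H} and put $Q=E_+-\hat H\ge0$. The restrictions of $Q$ to finite intervals are positive definite, and their inverses have positive entries. Let $\hat P$ be the determinant of the restriction to $[1,q-1]$.

\begin{lemma}\label{dualdet}
At Liouville scales, $\hat P\le Cq^2$.
\end{lemma}

\begin{proof}
With $\varphi_j=\varphi(x+j\alpha)$, reduction of order gives
\[
P_{q-1}(x,E_+)=\varphi_0\varphi_q\sum_{j=0}^{q-1}\frac1{\varphi_j\varphi_{j+1}}\le Cq.
\]
At frequency $p/q$ and phase $0$, the AMO and its dual on $\ell^2(\Z/q\Z)$ are conjugate by the discrete Fourier transform. So their characteristic polynomials have the same derivative at $E_+$. For each of the two operators, this derivative is the sum of the Dirichlet determinants on the intervals $[j+1,j+q-1]$, $0\le j<q$.

Replacing $p/q$ by $\alpha$ changes each diagonal entry by $O(\Delta)$, and each determinant by at most $\Delta e^{o(q)}$. For the AMO this follows from Lemma \ref{subexp} and telescoping. The same argument applies to the dual determinants. They are given by products of the matrices $\lambda\hat A$, where the dual cocycle $\hat A$ has Lyapunov exponent $-\ln\lambda$.

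So at frequency $\alpha$ the $q$ dual determinants have sum at most $Cq^2$. They are all positive, and $\hat P$ is one of them.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Th12}]
Let $\zeta$ be the even sequence supported in $|k|<q$ with $\zeta_0=1$ and $(Q\zeta)_k=0$ for $0<|k|<q$. Positivity of the inverse on $[1,q-1]$ gives $0\le\zeta\le\psi/\psi_0$. By Cramer's rule,
\[
Q\zeta=d\,e_0-b(e_q+e_{-q}),\qquad b=\lambda\zeta_{q-1}=\lambda^q/\hat P,
\]
for some number $d$. Pairing with $\psi$ gives $d=2b\psi_q/\psi_0$.

Let $\zeta'_k=\zeta_{k-q}$. Because $\zeta$ is even, the term of first order in $\Delta$ cancels:
\[
\langle Q\zeta',\zeta'\rangle=d+2(1-\cos2\pi q\alpha)\sum_k\cos(2\pi k\alpha)\zeta_k^2\le d+C\Delta^2 .
\]
Let $\psi'$ be the restriction of $\psi-\psi_0\zeta$ to $k\ge1$. On $k\ge1$ we have $Q\psi'=b\psi_0e_q$. So $\langle Q\psi',\zeta'\rangle=b\psi_0$ and $\langle Q\psi',\psi'\rangle=b\psi_0\psi_q$. The Cauchy--Schwarz inequality for $Q$ yields
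\[
b\psi_0\le\psi_q\Big(\frac{2b\psi_q}{\psi_0}+C\Delta^2\Big).
\]
Since $\psi_q\to0$, we get $b\le C\Delta^2\psi_q$ for large $n$. By Lemma \ref{dualdet}, at large Liouville scales
\[
a_{n+1}^2\lambda^{q_n}\le\frac{b\hat P}{(q\Delta)^2}\le C\psi_{q_n}.
\]
These terms are summable by Lemma \ref{ground}. At the other scales $a_{n+1}^2\lambda^{q_n}\le e^{c_0q_n/2}\lambda^{q_n}\le\lambda^{q_n/2}$. Hence \eqref{series} holds.
\end{proof}

\end{document}
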